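# There may be no Laflamme MAD families

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is consistent with ZFC that for every infinite almost disjoint family there is a divergent series of positive reals which converges on each member of the family. Hence ZFC does not prove that some MAD family lies in no $F_\sigma$ ideal. In the same model, one random real destroys every MAD family, and every Banach space with weak\*-sequential dual ball has Efremov's property $(\mathcal E)$.

## 1. Introduction

All ideals are proper and contain the finite sets. A *MAD family* is an infinite maximal almost disjoint family $\mathcal A\subseteq[\omega]^\omega$, and $\mathcal I(\mathcal A)$ is the ideal it generates. The family is *Laflamme* if it is contained in no $F_\sigma$ ideal. It is *$\mathbb P$-indestructible* if it remains maximal after forcing with $\mathbb P$.

Does ZFC prove that a Laflamme MAD family exists? Guzmán and Kalajdzievski [GK, after Definition 58 in the arXiv version] call this "a major open problem". We show that the answer is no. The same model shows that ZFC does not prove the existence of a random-indestructible MAD family.

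### Previous results

Laflamme [L] constructed a Laflamme family from CH, and Minami and Sakai [MS] constructed one from $\mathfrak p=\mathfrak c$. Brendle and Yatabe [BY] characterized random-indestructibility and gave consistent examples.

The *Shelah–Steprāns* MAD families are both Laflamme and random-indestructible. They are the MAD families for which no $F_\sigma$ *set* contains $\mathcal I(\mathcal A)$ and misses its dual filter [BGHR]. Brendle, Guzmán, Hrušák and Raghavan [BGHR] constructed them from $\mathfrak p=\mathfrak c$ and from $\diamondsuit(\mathfrak b)$. Pelayo-Gómez [P] recently constructed one from $\mathfrak d=\aleph_1$.

The strongest nonexistence result in this direction known to me is due to Raghavan [R] (see also [BGHR]): consistently there are no Shelah–Steprāns MAD families. This gives a separating $F_\sigma$ set for each MAD family, but not an $F_\sigma$ ideal. We obtain a summable ideal.

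### New results

**Theorem A.** If ZFC is consistent, then so is ZFC together with $\mathfrak b=\mathfrak c=\aleph_2$ and all of the following.

1. For every infinite almost disjoint family $\mathcal A\subseteq[\omega]^\omega$ there are reals $a_n>0$ with $\sum_n a_n=\infty$ and $\sum_{n\in A}a_n<\infty$ for all $A\in\mathcal A$. In particular, there are no Laflamme MAD families.
2. Adding one random real destroys every MAD family.
3. Let $K$ be a regular Hausdorff, sequentially compact space of countable tightness, let $P\subseteq K$, and let $x\in\overline P$. Then there is a sequence $(x_k)$ in $P$ such that $\sum\{1/(k+1):x_k\notin O\}<\infty$ for every neighbourhood $O$ of $x$.
4. Every Banach space with weak\*-sequential dual ball has property $(\mathcal E)$.

Property $(\mathcal E)$ says that each point in the weak\* closure of a bounded convex subset of the dual is the weak\* limit of a sequence from that set. Johnson–Lindenstrauss spaces have weak\*-sequential dual balls [MC]. Under CH, Avilés, Martínez-Cervantes and Rodríguez [AMR] constructed one that fails $(\mathcal E)$, and they left open whether this can be done in ZFC. By (4), it cannot.

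Statement (3) implies (4), as shown in Section 6. By the results cited above, all four statements therefore fail under CH, so each is independent of ZFC.

Theorem A follows from a single statement about ideals. A *weight* is a sequence $w=(w_k)_{k\in\omega}$ of positive rationals with $w_k\to0$ and $\sum_k w_k=\infty$. Write $w(E)=\sum_{k\in E}w_k$. Consider the following property of an ideal $\mathcal I$ on $\omega$.

> $(\dagger)$ For every sequence $C_0\supseteq C_1\supseteq\cdots$ of sets not in $\mathcal I$, there are infinite sets $X_j$ $(j\in\omega)$ such that $X_j\subseteq^* C_n$ for all $j,n$, and every $A\in\mathcal I$ has finite intersection with some $X_j$.

We call $(X_j)$ a *witness* for $(C_n)$.

**Theorem B.** Assume CH and $\diamondsuit(S)$, where $S=\{\alpha<\omega_2:\operatorname{cf}\alpha=\omega_1\}$. There is a ccc forcing extension in which $\mathfrak b=\mathfrak c=\aleph_2$ and the following holds. For every ideal $\mathcal I$ satisfying $(\dagger)$ and every weight $w$, there is $f:\omega\to\omega$ such that
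$$w(f^{-1}[A])<\infty\quad\text{for all }A\in\mathcal I.$$

The hypotheses of Theorem B hold in $L$.

### The method

Our argument resembles Miller's construction of a Sacks-destructible ultrafilter with property (s) [Mi]. He first places a perfect independent family in the filter and excludes every set that could witness preservation on that family. Every ultrafilter extending this initial part is then destructible, however the construction continues.

We do something similar for MAD families, with random forcing in place of Sacks forcing. The sets $f[R]$, where $R\subseteq\omega$ contains each $k$ independently with probability $1/(k+1)$, play the role of the perfect family. We arrange that every set which could witness preservation on them is already incompatible with an initial part of the MAD family.

Since all MAD families must be treated, $f$ is added by forcing, and the incompatibility must survive an iteration. The scheme of guessing with $\diamondsuit$ and preserving a hitting property comes from Brendle–Hrušák [BH] and Raghavan [R]. Preservation arguments of this kind go back to Baumgartner–Dordal [BD].

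The new ingredient is a version of Laver forcing with an ultrafilter in which the generic function may make errors of small total weight. These errors make both lemmas of Section 3 possible.

## 2. Laver forcing with summable errors

Fix a nonprincipal ultrafilter $U$ on $\omega$ and a weight $w$. We identify $k$ with $\{0,\dots,k-1\}$ and write $\mathbb Q^+$ for the positive rationals.

A *guide* is a function $T:\omega^{<\omega}\to U$. The set of *errors* of $t\in\omega^{\le\omega}$ against $T$ is
$$e_T(t)=\{k<|t|:t(k)\notin T(t{\restriction}k)\}.$$

A condition of $\mathbb L(U,w)$ is a pair $(s,\Phi)$ such that:

- $s\in\omega^{<\omega}$, called the *stem*;
- $\Phi$ is a finite set of pairs $(T,c)$, where $T$ is a guide, $c\in\mathbb Q^+$, and $w(e_T(s))<c$.

Put $(t,\Psi)\le(s,\Phi)$ if $t\supseteq s$ and $\Psi\supseteq\Phi$. Finitely many conditions with the same stem have a common extension, obtained by taking the union of their second coordinates. So $\mathbb L(U,w)$ is $\sigma$-centered. It has size $\mathfrak c$.

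The *slack* of a condition is
$$\operatorname{sl}(s,\Phi)=\min\{c-w(e_T(s)):(T,c)\in\Phi\}>0.$$
Define a guide $T_\Phi$ by $T_\Phi(t)=\bigcap_{(T,c)\in\Phi}T(t)$. If $\Phi=\emptyset$, the slack is $\infty$ and $T_\Phi(t)=\omega$. For $t\supseteq s$ we have
$$\operatorname{sl}(t,\Phi)\ \ge\ \operatorname{sl}(s,\Phi)-w\bigl(e_{T_\Phi}(t)\setminus|s|\bigr),\tag{2.1}$$
and $(t,\Phi)$ is a condition whenever the right side is positive.

In particular, following $T_\Phi$ lengthens the stem without changing the slack. So the union of the stems in a generic filter is a function $f:\omega\to\omega$. Let $\dot f$ be its name.

**Lemma 1.** $\mathbb L(U,w)$ adds a dominating real.

*Proof.* Partition $\omega$ into consecutive finite intervals $J_n$ with $w(J_n)\ge1$. Let $g$ be an increasing function in the ground model, and let $T(t)=\omega\setminus g(|t|)$. Any condition can be extended by adding $(T,c)$ for a large $c$, so $w(e_T(f))<\infty$. Thus all but finitely many $J_n$ contain some $k\notin e_T(f)$. For such $k$ we have $f(k)\ge g(k)\ge g(n)$. Hence $n\mapsto\max f[J_n]$ eventually dominates $g$. ∎

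### Approximating a name

Fix a name $\dot Z$ for a subset of $\omega$. For $t\in\omega^{<\omega}$ and $r\in\mathbb Q^+$, let
$$Y(t,r)=\{z\in\omega:\text{no condition with stem }t\text{ and slack}\ge r\text{ forces }z\notin\dot Z\}.$$
There are countably many such sets, and $Y(t,r)$ increases with $r$. They have three further properties.

**(Y1)** $Y(t^\frown a,r)\subseteq Y(t,r+w_{|t|})$ for every $a\in\omega$.

Indeed, suppose $(t,\Phi)$ has slack at least $r+w_{|t|}$ and forces $z\notin\dot Z$. Then $(t^\frown a,\Phi)$ is an extension with slack at least $r$.

**(Y2)** If $F\subseteq\omega$ is finite, then $\{a:Y(t^\frown a,r)\cap F\subseteq Y(t,r)\}\in U$.

Indeed, if $(t,\Phi)$ witnesses $z\notin Y(t,r)$, then $(t^\frown a,\Phi)$ witnesses $z\notin Y(t^\frown a,r)$ for every $a\in T_\Phi(t)$. Intersect the resulting members of $U$ over $z\in F\setminus Y(t,r)$.

**(Y3)** If some condition with stem $t$ forces $z\in\dot Z$, then $z\in Y(t,r)$ for all $r$.

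This holds because conditions with the same stem are compatible.

Call a condition $p=(s,\Phi)$ *$\varepsilon$-prepared*, where $\varepsilon\in\mathbb Q^+$, if
$$\operatorname{sl}(p)\ge3\varepsilon\qquad\text{and}\qquad w_k\le\varepsilon\ \text{ for all }k\ge|s|.$$
Every condition has prepared extensions with arbitrarily long stems: choose $\varepsilon$ small, follow $T_\Phi$, and use $w_k\to0$.

Given an $\varepsilon$-prepared $p=(s,\Phi)$, call $t\supseteq s$ *safe* if $(t,\Phi)$ is a condition with slack at least $2\varepsilon$. In that case $(t,\Phi)\le p$. The stem $s$ is safe. Also put
$$R_k=\{\varepsilon-w(e):e\subseteq k,\ w(e)<\varepsilon\}.$$
This is a finite subset of $\mathbb Q^+\cap(0,\varepsilon]$.

**Lemma 2.** Let $p=(s,\Phi)$ be $\varepsilon$-prepared. Suppose that a set $M(t,r)\in U$ is given for each safe $t$ and each $r\in R_{|t|}$. Then there is $q\le p$ with the following property.

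For every stem $t$ of a condition below $q$, there is $e\subseteq[\,|s|,|t|\,)$ with $w(e)<\varepsilon$ such that, writing
$$t_k=t{\restriction}k,\qquad r_k=\varepsilon-w(e\cap k),\qquad Y_k=Y(t_k,r_k)\qquad(|s|\le k\le|t|),$$
every $t_k$ is safe, and for $|s|\le k<|t|$:

- (i) if $k\in e$, then $Y_{k+1}\subseteq Y_k$;
- (ii) if $k\notin e$, then $t(k)\in M(t_k,r_k)$ and $Y_{k+1}=Y(t_k{}^\frown t(k),r_k)$.

*Proof.* Define a guide $T$ by
$$T(t)=\begin{cases}\omega&\text{if }|t|<|s|,\\[2pt] T_\Phi(t)\cap\bigcap_{r\in R_{|t|}}M(t,r)&\text{if }t\text{ is safe},\\[2pt] T_\Phi(t)&\text{otherwise.}\end{cases}$$
Since $e_T(s)=\emptyset$, the pair $q=(s,\Phi\cup\{(T,\varepsilon)\})$ is a condition below $p$.

Let $t$ be the stem of a condition below $q$, and put $e=e_T(t)$. Then $e\subseteq[\,|s|,|t|\,)$ and $w(e)<\varepsilon$, so $r_k\in R_k$. Moreover $e_{T_\Phi}(t_k)\setminus|s|\subseteq e$, so $t_k$ is safe by (2.1).

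If $k\in e$, then $r_{k+1}+w_k=r_k$, and (i) follows from (Y1). If $k\notin e$, then $r_{k+1}=r_k$ and $t(k)\in T(t_k)\subseteq M(t_k,r_k)$, which gives (ii). ∎

## 3. Two hitting lemmas

Call a forcing notion *good* if the following holds. For every weight $v$ and every name $\dot Z$ for a subset of $\omega$ with $\Vdash v(\dot Z)=\infty$, there is a countable family $\mathcal Y$ of sets of infinite $v$-weight such that, for every ground-model $H\subseteq\omega$,
$$\bigl(H\cap Y\text{ is infinite for all }Y\in\mathcal Y\bigr)\ \Longrightarrow\ \Vdash H\cap\dot Z\text{ is infinite}.$$

The first lemma will ensure that later stages of the iteration do not undo earlier ones. In it, $v$ need not be related to $w$.

**Lemma 3.** $\mathbb L(U,w)$ is good.

*Proof.* Given $v$ and $\dot Z$, let $\mathcal Y$ consist of those sets $Y(t,r)$ which have infinite $v$-weight. Let $H$ have infinite intersection with every member of $\mathcal Y$. Suppose, towards a contradiction, that $p=(s,\Phi)$ forces $H\cap\dot Z\subseteq l$ for some $l\in\omega$. We may assume that $p$ is $\varepsilon$-prepared.

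Let $t$ be safe and let $k=|t|$. The condition $(t,\Phi)$ witnesses that $H\cap Y(t,2\varepsilon)\subseteq l$. Hence $Y(t,2\varepsilon)\notin\mathcal Y$, that is,
$$v(Y(t,2\varepsilon))<\infty.\tag{3.1}$$
Choose a finite set $F_t$ with $v(Y(t,2\varepsilon)\setminus F_t)<2^{-k}$. For $r\in R_k$, put
$$M(t,r)=\{a:Y(t^\frown a,r)\cap F_t\subseteq Y(t,r)\}.$$
This set belongs to $U$ by (Y2). Since $r+w_k\le2\varepsilon$, (Y1) gives $Y(t^\frown a,r)\subseteq Y(t,2\varepsilon)$ for all $a$. Therefore
$$v\bigl(Y(t^\frown a,r)\setminus Y(t,r)\bigr)<2^{-k}\qquad\text{for }a\in M(t,r).\tag{3.2}$$

Take $q$ from Lemma 2. Put $b=v(Y(s,\varepsilon))+2$, which is finite by (3.1). Since $\Vdash v(\dot Z)=\infty$, some $q'\le q$ forces $E\subseteq\dot Z$ for a finite set $E$ with $v(E)>b$.

Let $t$ be the stem of $q'$, and use the notation of Lemma 2. By (i), (ii) and (3.2), we have $v(Y_{k+1}\setminus Y_k)<2^{-k}$ whenever $|s|\le k<|t|$. As $Y_{|s|}=Y(s,\varepsilon)$, it follows that $v(Y_{|t|})\le b$. But $E\subseteq Y_{|t|}$ by (Y3), a contradiction. ∎

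The second lemma describes what a single stage achieves.

**Lemma 4.** Let $\dot Z$ be an $\mathbb L(U,w)$-name for a subset of $\omega$ with $\Vdash w(\dot Z)=\infty$. There is a countable $\mathcal C\subseteq U$ such that, for every ground-model $X\subseteq\omega$ which meets each member of $\mathcal C$,
$$\Vdash\dot Z\cap\dot f^{-1}[X]\text{ is infinite}.$$

*Proof.* For $t\in\omega^{<\omega}$ and $r\in\mathbb Q^+$, put
$$C(t,r)=\{a:|t|\in Y(t^\frown a,r)\}.$$
Let $\mathcal C$ consist of those sets $C(t,r)$ which belong to $U$, and let $X$ meet each member of $\mathcal C$. Suppose, towards a contradiction, that $p=(s,\Phi)$ forces $\dot Z\cap\dot f^{-1}[X]\subseteq l$. We may assume that $p$ is $\varepsilon$-prepared and that $|s|\ge l$.

Let $t$ be safe, $k=|t|$ and $r\in R_k$. For $a\in X$, the pair $(t^\frown a,\Phi)$ is a condition below $p$ with slack at least $2\varepsilon-w_k\ge r$. It forces $\dot f(k)\in X$. Since $k\ge l$, it forces $k\notin\dot Z$. Thus $a\notin C(t,r)$.

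So $C(t,r)$ is disjoint from $X$, and hence $C(t,r)\notin U$. As $U$ is an ultrafilter, (Y2) now shows that
$$M(t,r)=\{a\notin C(t,r):Y(t^\frown a,r)\cap k\subseteq Y(t,r)\}$$
belongs to $U$.

Take $q$ from Lemma 2. Some $q'\le q$ forces $E\subseteq\dot Z$ for a finite set $E\subseteq\omega\setminus|s|$ with $w(E)\ge\varepsilon$. By lengthening the stem $t$ of $q'$, we may assume $E\subseteq|t|$. In the notation of Lemma 2, we claim that
$$Y_k\cap[\,|s|,k)\subseteq e\qquad(|s|\le k\le|t|).\tag{3.3}$$
This is trivial for $k=|s|$. Suppose it holds for some $k<|t|$.

- If $k\in e$, then $Y_{k+1}\subseteq Y_k$, so (3.3) holds for $k+1$.
- If $k\notin e$, then $t(k)\in M(t_k,r_k)$. This gives $k\notin Y_{k+1}$ and $Y_{k+1}\cap k\subseteq Y_k$, so again (3.3) holds for $k+1$.

By (Y3) and (3.3), $E\subseteq Y_{|t|}\cap[\,|s|,|t|\,)\subseteq e$. This contradicts $w(e)<\varepsilon\le w(E)$. ∎

The requirement that every condition force infinite weight is harmless in applications. Any name can be changed so that it denotes $\omega$ whenever its original value has finite weight.

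## 4. Iterating good forcings

**Lemma 5.** A finite support iteration $\langle\mathbb P_\alpha,\dot{\mathbb Q}_\alpha:\alpha<\delta\rangle$ whose iterands are forced to be ccc and good has a good limit $\mathbb P_\delta$.

*Proof.* We use induction on $\delta$. The case $\delta=0$ is trivial. Fix a weight $v$ and a $\mathbb P_\delta$-name $\dot Z$ with $\Vdash v(\dot Z)=\infty$.

*Case $\delta=\beta+1$.* Choose $\mathbb P_\beta$-names $\dot Y_n$ enumerating a family which witnesses the goodness of $\dot{\mathbb Q}_\beta$ for $\dot Z$. Apply the goodness of $\mathbb P_\beta$ to each $\dot Y_n$. The union of the resulting countable families works for $\dot Z$.

*Case $\operatorname{cf}\delta>\omega$.* By the ccc, $\dot Z$ is equivalent to a $\mathbb P_\beta$-name for some $\beta<\delta$, and the induction hypothesis applies.

*Case $\operatorname{cf}\delta=\omega$.* Let $(\delta_n)$ be increasing and cofinal in $\delta$. Let $\dot Y_n$ be a $\mathbb P_{\delta_n}$-name for
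$$\{z:\text{there is }q\in\mathbb P_\delta\text{ with }q{\restriction}\delta_n\in\dot G_{\delta_n}\text{ and }q\Vdash z\in\dot Z\}.$$
Since $\mathbb P_\delta$ forces $\dot Z\subseteq\dot Y_n$, the forcing $\mathbb P_{\delta_n}$ forces $v(\dot Y_n)=\infty$. Let $\mathcal Y_n$ witness the goodness of $\mathbb P_{\delta_n}$ for $\dot Y_n$, and put $\mathcal Y=\bigcup_n\mathcal Y_n$.

Suppose that $H$ has infinite intersection with every member of $\mathcal Y$, but $p\Vdash H\cap\dot Z\subseteq l$. Choose $n$ with $p\in\mathbb P_{\delta_n}$, and a $\mathbb P_{\delta_n}$-generic filter containing $p$. In its extension there is $z\in H\cap Y_n$ with $z\ge l$. Let $q$ witness $z\in Y_n$. Then $q{\restriction}\delta_n$ is compatible with $p$, so $q$ is compatible with $p$. But $q\Vdash z\in\dot Z$ and $p\Vdash z\notin\dot Z$, a contradiction. ∎

## 5. Proof of Theorem B

By the usual coding of pairs, $\diamondsuit(S)$ gives sets $D_\alpha\subseteq\alpha$ and ordinals $\eta_\alpha<\alpha$, for $\alpha\in S$, such that
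$$\{\alpha\in S:D_\alpha=D\cap\alpha\text{ and }\eta_\alpha=\eta\}\tag{5.1}$$
is stationary for all $D\subseteq\omega_2$ and $\eta<\omega_2$. Fix an absolute coding of sequences of rationals by subsets of $\omega$.

### The iteration

We define a finite support iteration of length $\omega_2$ with iterands
$$\dot{\mathbb Q}_\alpha=\mathbb L(\dot U_\alpha,\dot w^\alpha).$$
Write $G_\alpha$ for the generic filter on $\mathbb P_\alpha$, and put $W_\alpha=V[G_\alpha]$. Let $f_\alpha\in W_{\alpha+1}$ be the function added at stage $\alpha$.

Each iterand is ccc and has size continuum. By CH and the usual count of names, for $\alpha<\omega_2$ we may take $|\mathbb P_\alpha|\le\aleph_1$, and CH holds in $W_\alpha$. Once $\mathbb P_\alpha$ is defined, list all pairs consisting of a condition in $\mathbb P_\alpha$ and a nice $\mathbb P_\alpha$-name for a subset of $\omega$ as
$$(p_\xi,\dot A_\xi),\qquad\omega_1\cdot\alpha\le\xi<\omega_1\cdot(\alpha+1).$$
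Pairs with index $\xi<\alpha$ are thus listed before stage $\alpha$.

For $\alpha\in S$, work in $W_\alpha$ and put
$$\mathcal E_\alpha=\{\dot A_\xi^{G_\alpha}:\xi\in D_\alpha,\ p_\xi\in G_\alpha\}.$$
Let $U_\alpha$ be a nonprincipal ultrafilter disjoint from $\mathcal E_\alpha$, if there is one. Let $w^\alpha$ be the weight coded by $\dot A_{\eta_\alpha}^{G_\alpha}$, if that set codes a weight. Whenever a prescription does not apply, including when $\alpha\notin S$, choose the corresponding ultrafilter or weight arbitrarily.

Let $G$ be $\mathbb P_{\omega_2}$-generic and put $W=V[G]$. The forcing is ccc and has size $\aleph_2$, so $\mathfrak c\le\aleph_2$ in $W$. Any $\aleph_1$ reals of $W$ lie in a single $W_\alpha$ with $\alpha<\omega_2$. Lemma 1 therefore gives $\mathfrak b=\mathfrak c=\aleph_2$.

### Finding a suitable stage

In $W$, let $\mathcal I$ be an ideal satisfying $(\dagger)$, and let $w$ be a weight.

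**Claim.** There is $\alpha\in S$ such that:

- (a) $w^\alpha=w$;
- (b) $U_\alpha\cap\mathcal I=\emptyset$;
- (c) every decreasing sequence in $W_\alpha$ of sets outside $\mathcal I$ has a witness $(X_j)\in W_\alpha$.

In (c), "witness" refers to the full ideal $\mathcal I$ of $W$.

*Proof.* Choose a name $\dot{\mathcal I}$ for $\mathcal I$, and choose $\eta$ such that $\dot A_\eta^G$ codes $w$. In $V$, put
$$D=\{\xi<\omega_2:p_\xi\Vdash_{\mathbb P_{\omega_2}}\dot A_\xi\in\dot{\mathcal I}\}.$$
Then $\mathcal I=\{\dot A_\xi^G:\xi\in D,\ p_\xi\in G\}$.

For $\beta<\omega_2$, the model $W_\beta$ has only $\aleph_1$ reals. So in $W$ we can choose $h(\beta)<\omega_2$ such that:

- each $A\in\mathcal I\cap W_\beta$ equals $\dot A_\xi^G$ for some $\xi\in D\cap h(\beta)$ with $p_\xi\in G$;
- each decreasing sequence in $W_\beta$ of sets outside $\mathcal I$ has a witness in $W_{h(\beta)}$.

A ccc forcing preserves stationary subsets of $\omega_2$. Hence some $\alpha$ in the set (5.1) is closed under $h$. For this $\alpha$, (a) holds by construction.

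Since $\operatorname{cf}\alpha=\omega_1$, every real of $W_\alpha$ belongs to some $W_\beta$ with $\beta<\alpha$. This gives (c). It also gives $\mathcal E_\alpha=\mathcal I\cap W_\alpha$. Thus $\mathcal E_\alpha$ is an ideal in $W_\alpha$, and its dual filter extends there to a nonprincipal ultrafilter. So (b) holds by the choice of $U_\alpha$. ∎

### The function added at that stage works

Fix $\alpha$ as in the Claim and put $f=f_\alpha$. Suppose that $A\in\mathcal I$ and that $Z=f^{-1}[A]$ has infinite $w$-weight.

The model $W$ is an extension of $W_{\alpha+1}$ by a finite support iteration of the remaining iterands. That iteration is good by Lemmas 3 and 5. So there is a sequence $(Y_n)\in W_{\alpha+1}$ of sets of infinite $w$-weight such that
$$\text{if }H\in W_{\alpha+1}\text{ and every }H\cap Y_n\text{ is infinite, then }H\cap Z\text{ is infinite.}\tag{5.2}$$

In $W_\alpha$, choose a sequence of $\mathbb L(U_\alpha,w)$-names for the $Y_n$, each forced to have infinite weight. Apply Lemma 4 to each name and take the union of the resulting families. This gives a family $\mathcal C\subseteq U_\alpha$, countable in $W_\alpha$, such that
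$$\text{if }X\in W_\alpha\text{ meets every member of }\mathcal C,\text{ then every }f^{-1}[X]\cap Y_n\text{ is infinite.}\tag{5.3}$$

Taking finite intersections gives a decreasing sequence $(C_n)\in W_\alpha$ of members of $U_\alpha$ such that every member of $\mathcal C$ contains some $C_n$. By (b), no $C_n$ belongs to $\mathcal I$. By (c), the sequence has a witness $(X_j)\in W_\alpha$.

Choose $j$ with $X_j\cap A$ finite, and put $X=X_j\setminus A$. As a finite modification of $X_j$, the set $X$ belongs to $W_\alpha$. It is infinite and almost contained in every $C_n$, so it meets every member of $\mathcal C$.

By (5.3) and (5.2), the set $f^{-1}[X]\cap Z$ is infinite. But
$$f^{-1}[X]\cap Z=f^{-1}[X\cap A]=\emptyset.$$
This contradiction proves Theorem B. ∎

## 6. Proof of Theorem A

**Lemma 6.** If $\mathcal A$ is MAD, then $\mathcal I(\mathcal A)$ satisfies $(\dagger)$.

*Proof.* Let $(C_n)$ be a decreasing sequence of sets outside $\mathcal I(\mathcal A)$. We recursively choose distinct $B_j\in\mathcal A$ and infinite sets $X_j\subseteq B_j$.

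At step $j$, the sets $C_n\setminus\bigcup_{i<j}B_i$ are infinite and decreasing. Choose an infinite $X$ almost contained in all of them. By maximality, some $B_j\in\mathcal A$ has infinite intersection with $X$, and it must differ from the earlier $B_i$. Put $X_j=X\cap B_j$.

A member of $\mathcal I(\mathcal A)$ has infinite intersection with only finitely many $B_j$. So $(X_j)$ is a witness. ∎

From now on, work in the model of Theorem B, with $w_k=1/(k+1)$.

**Proof of (1).** Extend the given family to a MAD family $\mathcal A$. By Lemma 6 and Theorem B, there is $f$ with $w(f^{-1}[A])<\infty$ for all $A\in\mathcal I(\mathcal A)$. Put
$$a_n=2^{-n}+w(f^{-1}[\{n\}]).$$
Each $a_n$ is finite because $\{n\}\in\mathcal I(\mathcal A)$. We have $\sum_n a_n\ge w(\omega)=\infty$, while
$$\sum_{n\in A}a_n\le2+w(f^{-1}[A])<\infty\qquad(A\in\mathcal A).$$
The ideal $\{E:\sum_{n\in E}a_n<\infty\}$ contains $\mathcal A$. It is the union of the closed sets $\{E:\sum_{n\in E}a_n\le m\}$ for $m\in\omega$, so it is $F_\sigma$. ∎

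**Proof of (2).** Let $\mathcal A$ be MAD and take $f$ as above. Choose independent Borel sets $E_k\subseteq[0,1]$ of Lebesgue measure $w_k$, and put $R_x=\{k:x\in E_k\}$.

By the two Borel–Cantelli lemmas, each of the following holds for almost every $x$:

- $R_x$ is infinite;
- $R_x\cap f^{-1}[A]$ is finite, for any fixed $A\in\mathcal I(\mathcal A)$.

These conditions define Borel sets coded in our model. So a real $x$ which is random over the model satisfies all of them. Taking $A$ to be a singleton shows that $f$ is finite-to-one on $R_x$, so $f[R_x]$ is infinite. For each $A\in\mathcal A$, the set
$$f[R_x]\cap A=f\bigl[R_x\cap f^{-1}[A]\bigr]$$
is finite. Hence $\mathcal A$ is not maximal after adding $x$. ∎

**Proof of (3).** If $x\in P$, take a constant sequence. Otherwise, by countable tightness we may assume that $P$ is countably infinite. Consider the ideal
$$\mathcal I=\{A\subseteq P:x\notin\overline A\}.$$
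We check $(\dagger)$. Let $(C_n)$ be a decreasing sequence of subsets of $P$, each having $x$ in its closure. Let $L\subseteq K$ be the set of limits of convergent injective sequences in $P$ whose ranges are almost contained in every $C_n$.

If $O$ is a closed neighbourhood of $x$, then each $C_n\cap O$ is infinite. Choose distinct points $y_n\in C_n\cap O$. A convergent subsequence has its limit in $L\cap O$. By regularity, $x\in\overline L$.

By countable tightness, there are points $z_j\in L$ with $x\in\overline{\{z_j:j\in\omega\}}$. Let $X_j$ be the range of a sequence witnessing $z_j\in L$. If $A\subseteq P$ has infinite intersection with every $X_j$, then $\overline A$ contains every $z_j$, and hence contains $x$. So $(X_j)$ is a witness for $(C_n)$.

Theorem B now gives $f:\omega\to P$ with $w(f^{-1}[A])<\infty$ for all $A\in\mathcal I$. For every neighbourhood $O$ of $x$ we have $P\setminus O\in\mathcal I$. So $x_k=f(k)$ is as required. ∎

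**Proof of (4).** Let $K$ be the dual ball of a Banach space $X$, with the weak\* topology, and assume that $K$ is sequential. A compact Hausdorff sequential space is sequentially compact and has countable tightness, so (3) applies to $K$.

Let $C\subseteq X^*$ be bounded and convex, and let $x^*$ lie in its weak\* closure. After scaling, we may assume $C\subseteq K$. Take a sequence $(x_k^*)$ in $C$ as in (3). For $y\in X$ and $\varepsilon>0$, the set
$$E=\{k:|x_k^*(y)-x^*(y)|\ge\varepsilon\}$$
has finite $w$-weight. For all $m$ and all $n\ge1$,
$$\frac{|E\cap n|}{n}\le\frac mn+w(E\setminus m),$$
so $E$ has asymptotic density zero. Since $(x_k^*(y))$ is bounded, it follows that $\frac1n\sum_{k<n}x_k^*(y)\to x^*(y)$.

Thus the averages $\frac1n\sum_{k<n}x_k^*$, which belong to $C$, converge weak\* to $x^*$. This completes the proof of Theorem A. ∎

### Two further consequences

Recall the Katětov order: $\mathcal I\le_K\mathcal J$ if there is $f:\omega\to\omega$ with $f^{-1}[A]\in\mathcal J$ for all $A\in\mathcal I$.

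**Corollary 7.** In the model of Theorem B, $\mathcal I(\mathcal A)\le_K\mathcal J$ for every MAD family $\mathcal A$ and every tall analytic P-ideal $\mathcal J$.

*Proof.* By Solecki's theorem [So], there is a lower semicontinuous submeasure $\varphi$ with $\mathcal J=\{E:\lim_n\varphi(E\setminus n)=0\}$. Tallness implies $\varphi(\{k\})\to0$. Choose a weight $v$ with $v_k\ge\varphi(\{k\})$ for all but finitely many $k$. Every set of finite $v$-weight then lies in $\mathcal J$. Apply Lemma 6 and Theorem B with $v$. ∎

Finally, $\mathfrak b=\mathfrak c$ implies that there is a Cohen-indestructible MAD family [H, K]. So in our model there are Cohen-indestructible MAD families but no random-indestructible ones. The ZFC existence problems for Cohen- and Sacks-indestructible MAD families are not settled here.
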